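\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\newtheorem*{ThC}{Theorem C}
\newcommand{\na}{\nabla}
\newcommand{\pl}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}
\title{On the Weyl Problem for Einstein Four-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every metric on $S^3$ with positive scalar curvature is induced on the mean convex boundary of a Ricci-flat four-ball. The same holds for each negative Einstein constant. The main step is a bound for the mean curvature which assumes nothing about the curvature of the filling.
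\end{abstract}

\section{Introduction}

The classical solution of the Weyl problem, due to Nirenberg \cite{Ni} and Pogorelov \cite{Po}, reads as follows.

\begin{thm*}
Let $\kappa\ge0$. A smooth metric on $S^2$ with Gauss curvature greater than $-\kappa$ is induced on the boundary of a smooth convex body in the three-dimensional model space of curvature $-\kappa$.
\end{thm*}

Lin and Wang \cite{LW} gave a proof of the hyperbolic case by the continuity method. Their estimate of the mean curvature also covers the degenerate case, with a $C^{1,1}$ solution. See Guan--Lu \cite{GL} for other ambient spaces.

In higher dimensions the embedding of a metric as a hypersurface is overdetermined. However, a three-manifold has constant curvature exactly when it is Einstein. The theorem therefore solves a Dirichlet problem for the Einstein equation on the three-ball, and this problem makes sense in every dimension. Schlenker \cite{Sc} solved it near hyperbolic manifolds with convex umbilic boundary. Anderson \cite{An08} developed the local theory of Einstein metrics on manifolds with boundary; see also \cite{AA,AH,Wi}. Liu \cite{Liu} proved compactness theorems in dimension four when the boundary is mean convex and its second fundamental form is under control. For the related problem at conformal infinity, equivariant Poincar\'e--Einstein fillings of positive conformal classes on $S^3$ have recently been constructed in \cite{Lo,MWYZ}. For the Dirichlet problem itself, the published existence results known to us in dimension four are perturbative or concern explicit symmetric families.

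Let $M$ be the closed four-ball and $\Sigma=\pl M=S^3$. Given a metric $\gamma$ on $\Sigma$ and a number $\kappa\geq0$, a \emph{filling} of $(\gamma,\kappa)$ is a metric $g$ on $M$, smooth up to the boundary, such that
\[
\Ric_g=-3\kappa g,\qquad g|_{T\Sigma}=\gamma,\qquad H>0 .
\]
Here $H$ is the mean curvature of $\Sigma$, so that $H=3$ for the Euclidean unit ball. We prove the following global existence theorem.

\begin{ThA}
Let $\gamma$ be a smooth metric on $S^3$ with positive scalar curvature. Then $(\gamma,\kappa)$ has a filling for every $\kappa\ge0$. In particular, $\gamma$ is the boundary metric of a Ricci-flat metric on the closed four-ball.
\end{ThA}

The proof has the three parts of the continuity method. Connectedness is the theorem of Marques \cite{Ma} on metrics of positive scalar curvature. In place of openness we write the Dirichlet problem as a Fredholm equation and count its solutions modulo two. The round sphere has exactly one Ricci-flat filling, and it is infinitesimally rigid. Closedness rests on the following analogue of Weyl's estimate.

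\begin{ThB}
Let $\mathcal K$ be a set of pairs $(\gamma,\kappa)$ with $R_\gamma>0$ and $\kappa\ge0$ which is compact in the smooth topology. There is a constant $C$, depending only on $\mathcal K$, such that every filling of a pair in $\mathcal K$ satisfies
\[
\max_\Sigma H\le C .
\]
\end{ThB}

The ambient metric is now an unknown, so the Codazzi equation has an error term, a part of the Weyl tensor, on which we have no pointwise control. The Gauss--Bonnet formula bounds the Weyl tensor only in the critical space $L^2(M)$. We absorb the error by adding to $\log H$ a logarithmic potential of this curvature energy. The idea is in the spirit of Brezis--Merle \cite{BM}, and it works because the linearized Gauss equation degenerates to a two-dimensional Laplacian where $H$ is large. Two other ingredients adapt known ideas. One is the Jacobi inequality for the three-dimensional $\sigma_2$ equation (Warren--Yuan \cite{WY}, Qiu \cite{Qi}), whose gradient term we use for localization as in Shankar--Yuan \cite{SY}. The other is an integral version of the mechanism by which positive curvature excludes edges in Heinz's work \cite{He}.

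Together with the exclusion of interior bubbles, due to Chang--Ge \cite{CG}, Theorem B gives

\begin{ThC}
Every sequence of fillings of pairs in $\mathcal K$ has a subsequence which converges smoothly to a filling, after pulling back by diffeomorphisms equal to the identity on $\Sigma$.
\end{ThC}

In general relativity, Weyl's theorem supplies the reference term of the Brown--York mass \cite{BY}. Theorem A supplies a vacuum reference one dimension higher, where a Euclidean embedding usually does not exist. We do not prove that the filling is unique, and we do not treat the wider range $R_\gamma>-6\kappa$.

Section 2 collects the formulae and the bounds that come from harmonic functions. Section 3 treats the round ball. Section 4 contains the integral inequalities from which Theorem B is derived in Section 5. Theorems C and A are proved in Section 6. The appendix concerns harmonic coordinates at the boundary.

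\section{The boundary of an Einstein ball}

Let $g$ be a filling of a pair in $\mathcal K$. Positive constants $c,C$ depend only on $\mathcal K$. We write $D$ and $\na$ for the connections of $g$ and $\gamma$, $|x-y|$ for the distance of $\gamma$, and $B_r(x)$ for its balls. Integrals with no domain are over $\Sigma$.

Let $\nu$ be the outer normal and $A$ the second fundamental form, with eigenvalues $\lambda_i$. Put
\[
P=H\gamma-A,\qquad |\xi|_P^2=P(\xi,\xi),\qquad a=\max(0,-\min\lambda_i).
\]
The contracted Gauss and Codazzi equations are
\begin{equation}\label{constr}
H^2-|A|^2=S:=R_\gamma+6\kappa,\qquad \dv P=0 .
\end{equation}
They imply $H\ge3\sqrt\kappa+c$, $-H/3<\lambda_i<H$, and
\begin{equation}\label{Pbound}
\frac cH\le H-|A|,\qquad \frac cH\,\gamma\le P\le\frac43H\gamma,\qquad
\sum_{i,j,k}(A_{ij}\xi_k-A_{ik}\xi_j)^2\le4H|\xi|_P^2 .
\end{equation}
Let $W$ be the Weyl tensor of $g$, let $E=W(\cdot,\nu,\cdot,\nu)$, and let $G=\Ric_\gamma-\frac12R_\gamma\gamma$. The full Gauss and Codazzi equations give
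\begin{equation}\label{GC}
E=\kappa\gamma-G-\cof A,\qquad T_{ijk}:=\na_kA_{ij}-\na_jA_{ik}=\pm W(\nu,e_i,e_j,e_k).
\end{equation}
In particular, since $\max\lambda_i\ge H/3$,
\begin{equation}\label{Ha}
Ha\le C(|E|+1).
\end{equation}

For $p\in M$ let $t(p)$ be the distance to $\Sigma$ and $\pr(p)$ a nearest boundary point, which is unique almost everywhere. Define the boxes
\[
Q_r(x)=\{p:\ \pr(p)\in B_r(x),\ t(p)<r\}.
\]
By the Heintze--Karcher comparison, the normal exponential map has Jacobian at most one, and $t\le C$. Thus $|Q_r(x)|\le Cr^4$.

The use of Reilly's formula in the next lemma follows Miao--Wang \cite{MW}.

\begin{lem}\label{harm}
{\rm(a)} If $f$ is harmonic on $M$ and $\|f\|_{C^2(\Sigma)}\le1$, then $|Df|\le C$.

{\rm(b)} $|x-y|\le Cd_g(x,y)$ for $x,y\in\Sigma$. Hence the $g$-ball of radius $r$ about $x$ lies in $Q_{Cr}(x)$.

{\rm(c)} Let $f^1,f^2,f^3$ be harmonic, with uniformly smooth boundary values that are normal coordinates near $x$. For $r\le c$,
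\begin{equation}\label{morrey}
\sum_j\int_{Q_r(x)}|D^2f^j|^2+\int_{B_r(x)}H\le Cr^2 .
\end{equation}
\end{lem}

\begin{proof}
On $\Sigma$ a harmonic function satisfies
\begin{equation}\label{reilly}
\tfrac12\pl_\nu|Df|^2=-Hf_\nu^2-A(\na f,\na f)-f_\nu\Delta_\gamma f+\langle\na f,\na f_\nu\rangle .
\end{equation}
By Bochner's formula $|Df|^2+3\kappa f^2$ is subharmonic, so it has its maximum on $\Sigma$. At that point its tangential derivative vanishes, which gives $|f_\nu\na f_\nu|\le C$, and its normal derivative is nonnegative. If $|f_\nu|\ge1$ there, then \eqref{reilly} gives $Hf_\nu^2\le C|f_\nu|+CH$. This proves (a). Applying (a) to the components of the inclusion $S^3\subset\R^4$ gives (b).

For (c), let $\zeta$ be a cutoff function of $d_g(x,\cdot)$ at scale $r$. Multiply Bochner's formula by $\zeta^2$, integrate, and integrate the last term of \eqref{reilly} by parts on $\Sigma$. By (a) and (b),
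\[
\tfrac12\int_M\zeta^2|D^2f^j|^2+\int\zeta^2A(\na f^j,\na f^j)\le Cr^2 .
\]
Finally $\sum_jA(\na f^j,\na f^j)\ge H/2$ on the support of $\zeta$.
\end{proof}

We measure curvature energy by the following measure on $M$, whose second part is carried by $\Sigma$:
\[
\mu=|W|^2dv_g+\Big(H+\frac{|E|^2}H\Big)dv_\gamma .
\]

\begin{lem}\label{energy}
$\mu(M)\le C$.
\end{lem}

\begin{proof}
With $|W|^2=W_{abcd}W^{abcd}$, the Chern--Gauss--Bonnet formula \cite{Ch} is
\begin{equation}\label{GB}
\int_M\Big(\frac18|W|^2+3\kappa^2\Big)-\int(G\cdot A+\det A)=4\pi^2 .
\end{equation}
An identity for elementary symmetric functions gives
\begin{equation}\label{det}
-\det A=\frac{|\cof A|^2}{2H}-\frac{S^2}{8H}.
\end{equation}
Now use $|G\cdot A|\le CH$, \eqref{morrey} and \eqref{GC}.
\end{proof}

\begin{lem}\label{weakT}
If $r\le c$ and $\Theta$ is a tensor field on $\Sigma$ supported in $B_r(x)$ with $|\Theta|+r|\na\Theta|\le1$, then
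\[
\Big|\int\langle T,\Theta\rangle\Big|\le Cr\,\mu(Q_{Cr}(x))^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\zeta$ be a function on $\Sigma$ with the same support and bounds. By Lemma \ref{harm}(b) it extends to a function supported in $Q_{Cr}(x)$ with $|\zeta|+r|D\zeta|\le C$. Regard $W$ as a two-form with values in $\Lambda^2$; it is closed by the Bianchi identity. Apply Stokes' theorem to the three-form
\[
\langle W,*(df^k\wedge df^l)\rangle\wedge\zeta\,df^j .
\]
By \eqref{morrey} the integral over $M$ is at most $Cr\|W\|_{L^2(Q_{Cr})}$.

On $\Sigma$ the form $*(df^k\wedge df^l)$ equals $\pm\nu\wedge *_\gamma(df^k\wedge df^l)$ plus a bounded tangential form. The first part yields $\zeta$ times a component of $T$ in a smooth frame, and every component arises in this way. The second part yields purely tangential components of $W$, which are $O(|E|)$. By Cauchy--Schwarz and \eqref{morrey},
\begin{equation}\label{EL1}
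\int_{B_r(x)}|E|\le Cr\,\mu(Q_r(x))^{1/2}.
\end{equation}
The lemma follows.
\end{proof}

\section{The infinitesimal rigidity}

\begin{prop}\label{round}
Let $\gamma$ be the unit round metric and $\kappa=0$. Every filling is isometric to the Euclidean unit ball $g_0$. If $h$ is smooth, $\Ric'_{g_0}(h)=0$ and $h|_{T\Sigma}=0$, then $h=\mathcal L_Xg_0$ for a vector field $X$ vanishing on $\Sigma$.
\end{prop}

\begin{proof}
Here $G=-\gamma$ and $S=6$, so \eqref{GB} becomes
\begin{equation}\label{GBround}
\frac18\int_M|W|^2=4\pi^2-\int(H-\det A).
\end{equation}
We have $H\ge3$ and $|\cof A|^2\ge3$, so $\det A\le1$ by \eqref{det}. Since $|\Sigma|=2\pi^2$, it follows that $W=0$ and $A=\gamma$. The developing map is then an isometry onto the unit ball.

The metrics $g_0+\tau h$ have the same boundary metric and Ricci tensor $O(\tau^2)$. Hence \eqref{GBround} holds for them up to $O(\tau^4)$. Writing $A=I+\alpha$, we have
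\[
H-\det A=2-\tfrac12\big((\operatorname{tr}\alpha)^2-|\alpha|^2\big)-\det\alpha .
\]
The linearized Gauss equation gives $H'=0$. The coefficient of $\tau^2$ in \eqref{GBround} is therefore
\[
\frac18\int_M|W'|^2=-\frac12\int|A'|^2 .
\]
Thus the linearized curvature vanishes, and $h=\mathcal L_Xg_0$. Moreover $X$ preserves both fundamental forms of $\Sigma$ to first order, so it agrees on $\Sigma$ with a Killing field, which we subtract.
\end{proof}

\section{Integral inequalities}

\subsection{The Jacobi inequality}

\begin{lem}\label{jacobi}
There is $c_0\in(0,1)$, depending only on $\mathcal K$, such that for $p\ge3$, $\psi\in C^{1,1}(\Sigma)$ and $F=\log H+\psi$,
\begin{equation}\label{jac}
\int e^{pF}\Big(cp|\na F|_P^2+c\frac{|\na E|^2}{H^3}+c_0|\na\psi|_P^2+P\cdot\na^2\psi\Big)\le Cp\int e^{pF}\Big(H+\frac{|W|^2}H\Big).
\end{equation}
\end{lem}

\begin{proof}
Put
\[
q=\na_kA_{ij}\na_jA_{ik}-|\na H|^2=|\na A|^2-|\na H|^2-\tfrac12|T|^2 .
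\]
We first show that
\begin{equation}\label{q}
q\ge(1+c)\frac{|\na H|_P^2}H+c\frac{|\na E|^2}{H^2}-C|W|^2-C .
\end{equation}
Diagonalize $A$ at a point. Let $\Xi$ be the sum of $(\na_kA_{ij})^2$ over the triples whose entries are not all equal. Since $\na_iA_{ik}=\na_kA_{ii}+O(|W|)$,
\[
|\na A|^2\ge\sum_kq_k+c\,\Xi-C|W|^2,\qquad q_k=(\na_kA_{kk})^2+2.9\sum_{i\ne k}(\na_kA_{ii})^2 .
\]
Let $l_i=\lambda_i/H$, so that $\sum l_i^2\le1$. Differentiating \eqref{constr} gives $\sum_il_i\na_kA_{ii}=H_k-S_k/(2H)$. By Cauchy--Schwarz,
\[
q_k\ge(1+\beta_k)\Big(H_k-\frac{S_k}{2H}\Big)^2,\qquad \beta_k=\frac{1.9(1-l_k^2)}{1+1.9\,l_k^2}\ge1.04\,(1-l_k).
\]
The last inequality holds because the concave function $1.9(1+l)-1.04(1+1.9\,l^2)$ is positive at $l=-\frac13$ and at $l=1$. As $1-l_k\ge cH^{-2}$, we obtain
\[
q_k-H_k^2\ge1.02\,(1-l_k)H_k^2-C .
\]
Also $\sum(1-l_k)H_k^2=|\na H|_P^2/H$.

In $\na\cof A$, the derivative $\na_kA_{kk}=H_k+O(\Xi^{1/2})$ is multiplied only by eigenvalues $\lambda_j$ with $j\ne k$, and these satisfy $\lambda_j^2\le2H(H-\lambda_k)$. Hence $|\na E|^2\le C(H^2\Xi+H|\na H|_P^2+1)$, and \eqref{q} follows.

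Next consider the vector field
\[
V_k=A_{ij}\na_jA_{ik}-A_{ik}H_i=P_{ki}H_i-U_k,\qquad U_k=\tfrac12S_k+A_{ij}T_{ijk}.
\]
Commuting derivatives and using $\dv A=dH$ gives $\dv V=q+O(H^2)$. By \eqref{Pbound}, $|U\cdot\xi|\le C(1+|W|)H^{1/2}|\xi|_P$. Multiply the formula for $\dv V$ by $e^{pF}/H$ and integrate by parts. This produces the term $\int e^{pF}|\na\log H|_P^2$, which is absorbed by \eqref{q}, and leaves
\begin{align*}
&\int e^{pF}\Big(c|\na\log H|_P^2+c\frac{|\na E|^2}{H^3}+pP(\na F,\na\log H)\Big)\\
&\qquad\le C\int e^{pF}\Big(H+\frac{|W|^2}H+\frac{1+|W|}{H^{1/2}}\big(p|\na F|_P+|\na\log H|_P\big)\Big).
\end{align*}
Since $\dv P=0$, we also have $\int e^{pF}\big(P\cdot\na^2\psi+pP(\na F,\na\psi)\big)=0$. Add the two relations, apply Young's inequality, and use $\na\psi=\na F-\na\log H$.
\end{proof}

\subsection{Logarithmic potentials}

Let $r(x,y)$ be a fixed smooth, concave, nondecreasing function of $|x-y|$ which equals $|x-y|$ for small distances and is constant beyond half the injectivity radius. For $\sigma>0$ put
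\[
n_\sigma(r)=\frac{\sigma}{r(r+\sigma)^2}.
\]
Near the diagonal $\na^2r=r^{-1}(\gamma-dr^2)+O(r)$. With $P_{rr}=P(\na r,\na r)$, we have $2H-P_{rr}\ge\frac23H$ and $H-P_{rr}\ge-a$. Therefore, everywhere,
\begin{equation}\label{logker}
P\cdot\na^2\log(r+\sigma)\ge\frac23Hn_\sigma(r)-\frac{2a}{(r+\sigma)^2}-CH .
\end{equation}
Likewise $P\cdot\na^2r\ge H/(2r)$ for small $r$. Testing this against the square of a cutoff of $\varphi$ gives, for $R\le c$, the Hardy inequality
\begin{equation}\label{hardy}
\int_{B_R(y)}\frac{\varphi^2H}{r(\cdot,y)}\le C\int_{B_{2R}(y)}\Big(R|\na\varphi|_P^2+\frac{\varphi^2H}R\Big).
\end{equation}

\subsection{Exclusion of edges}

The term $H$ on the right of \eqref{jac} comes from the curvature of $\gamma$. The next lemma will absorb it.

\begin{lem}\label{edge}
For each large $J$ there are constants $d_J,C_J>0$ with the following property. Every filling admits a number $d\in[d_J,1/J]$ and a measure $m_d$ on $\Sigma$ with $m_d(\Sigma)\le C$ such that, for all Lipschitz $\varphi$,
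\[
J\int\varphi^2H\le C\int\Big(|\na\varphi|_P^2+\varphi^2\frac{|W|^2}H+\varphi^2HN_d\Big)+C_J\int\varphi^2 ,
\]
where $N_d(x)=\int n_d(r(x,y))\,dm_d(y)$. The constant $C$ does not depend on $J$.
\end{lem}

\begin{proof}
\emph{Choice of the scale.} By \eqref{morrey} there is $C_1$ such that $dH\le C_1$ on at least half of any ball $B_{d/2}(x)$. Choose $J^2$ values of $d\le1/J$ for which the intervals $[1/(Jd),C_1/d]$ are disjoint. For one of them the measure
\[
m_d=\pr_*\mu+J^2H\,1_{\{1/J\le dH\le C_1\}}\,dv_\gamma
\]
has mass at most $C$. Let $I(x)$ be the average of $(dH)^{-1}$ over $B_{d/2}(x)$. Wherever $dH\le C_1$, either $(dH)^{-1}\ge J$ or $J^2dH\,1_{\{1/J\le dH\le C_1\}}\ge J$. Hence
\begin{equation}\label{JI}
J\le C(I+N_d).
\end{equation}

\emph{Smoothing.} Let $\phi\ge0$ be a smooth radial function supported in the unit ball of $\R^3$, of integral one and positive on the closed ball of radius $\frac12$. By Newton's theorem there is a radial function $k$, supported in the unit ball, with $\Delta k=\phi-\delta_0$. Put $k_d=d^{-2}k(r/d)$. Then $|k_d|+r|k_d'|\le C/(dr)$, and \eqref{morrey} gives
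\begin{equation}\label{kbound}
\int(|k_d|+r|k_d'|)(r(x,y))\,H(y)\,dy\le C .
\end{equation}
Let $\tau_{xy}$ denote parallel transport along short geodesics. For a tensor field $Y$ set
\[
\tilde Y(x)=\int k_d(r(x,y))\,\tau_{xy}Y(y)\,dy,
\]
and let $w=\tilde H=\operatorname{tr}\tilde A$. Then $|\tilde A|+|w|\le C$.

The derivative of $r$ in $x$ is minus its derivative in $y$ along the transported vector, and the derivatives of $\tau_{xy}$ vanish on the diagonal. Integrating by parts, we find
\[
\na\tilde A-\widetilde{\na A}=\int k_d\,\Theta(x,y)A(y)\,dy ,
\]
with $\Theta$ smooth and zero on the diagonal. By \eqref{kbound} this remainder is bounded in $C^1$. Consequently $\dv\tilde A-dw$ is bounded in $C^1$, and
\[
\hat T_{ijk}:=\na_k\tilde A_{ij}-\na_j\tilde A_{ik}=\tilde T_{ijk}+O(1).
\]
Decompose $k_d$ dyadically and apply Lemma \ref{weakT}. Summing over $R=2^{-j}d$, $j\geq0$, we get
\begin{equation}\label{That}
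|\tilde T|^2\le C\Big(\frac1d\sum_R\mu(Q_{CR}(x))^{1/2}\Big)^2\le\frac Cd\sum_R\frac{\mu(Q_{CR}(x))}R\le CN_d .
\end{equation}

\emph{The inequality for $w$.} Again by \eqref{kbound},
\[
\Delta\tilde A=d^{-4}\int\phi(r/d)\,\tau_{xy}A(y)\,dy-\frac Ad+O(1).
\]
We have $P\cdot A=S$. By \eqref{Pbound},
\[
P(x)\cdot\tau_{xy}A(y)\ge H(x)\big(H(y)-|A(y)|\big)\ge c\,\frac{H(x)}{H(y)} .
\]
Furthermore $\na^k\hat T_{ijk}=\Delta\tilde A_{ij}-\na_i\na_jw+O(1)$, and the trace of this tensor is $\dv(dw-\dv\tilde A)=O(1)$. Contracting with $P=H\gamma-A$ gives
\[
P\cdot\na^2w\ge cHI+A^{ij}\na^k\hat T_{ijk}-CH-C/d .
\]
Multiply by $e^w\varphi^2$ and integrate by parts. The left side becomes
\[
-\int e^w\big(\varphi^2|\na w|_P^2+2\varphi P(\na\varphi,\na w)\big).
\]
Since $\hat T_{ijk}$ is skew in $j,k$, the last inequality of \eqref{Pbound} bounds the term containing it by
\[
C\int\Big(\varphi^2|T||\hat T|+H^{1/2}|\hat T|\big(\varphi^2|\na w|_P+|\varphi||\na\varphi|_P\big)\Big).
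\]
Young's inequality and the bound for $w$ now yield
\[
\int\varphi^2HI\le C\int\Big(|\na\varphi|_P^2+\varphi^2\Big(\frac{|W|^2}H+H|\hat T|^2+H+\frac1d\Big)\Big).
\]
Combine this with \eqref{JI} and \eqref{That}. For large $J$ the term $C\int\varphi^2H$ is absorbed on the left.
\end{proof}

\section{The estimate of the mean curvature}

We prove Theorem B. Let $g_i$ be fillings of a convergent sequence of pairs in $\mathcal K$. It suffices to bound $H$ along a subsequence. We usually drop the index $i$.

We need the following local estimate, which is proved in the appendix.

\begin{lem}\label{local}
There are $\ep_0,\theta>0$, depending only on $\mathcal K$, with the following property. If
\[
R\le\ep_0,\qquad R\int_{B_R(x)}H^4\le\ep_0^4,\qquad\mu(Q_R(x))\le\ep_0,
\]
then there is a harmonic chart of size $8\theta R$ at $x$, in the sense of the appendix, and
\[
\|W\|^2_{L^4(B_{\theta R}(x))}\le CR^{1/2}\int_{B_{R/2}(x)}|\na E|^2+CR^{-5/2}\mu(Q_{R/2}(x)).
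\]
\end{lem}

\subsection{The weight}

Four parameters will be fixed in this order: $\ep$ small, $\Lambda$ large, $r_0$ small, and $J$ large. The constants $c,C$ depend on none of them, $C_\ep$ may depend on $\ep$, and $C_0$ may depend on $\ep,\Lambda,r_0$. The constants $c',C'$ may depend on all four. A further radius $r_1\le r_0/10$ remains free. No constant depends on $r_1$ or on $i$.

Push $\mu_i$ forward to $\Sigma\times[0,\infty)$ by $(\pr,t)$. By Lemma \ref{energy} a subsequence converges weakly to a finite measure $\mu_\infty$. Let
\[
Z=\{z\in\Sigma:\ \mu_\infty(\{(z,0)\})\ge\Lambda^{-2}\},
\]
a finite set. Choose $r_0$ so that the balls $B_{3r_0}(z)$, $z\in Z$, are disjoint, and so that each set $\bar B_{2r_0}(x)\times[0,r_0]$, with $Z\times\{0\}$ removed, has measure less than $2\Lambda^{-2}$. Put
\[
\rho=\min(\operatorname{dist}(\cdot,Z),1),\qquad s=\rho-r_1,\qquad U=\{s>0\},\qquad m=\pr_*\big(\mu|_{\{t<r_0\}}\big)\big|_U .
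\]
Once $r_1$ is given, for all large $i$ we have
\begin{equation}\label{small}
m(B_{r_0}(x))\le2\Lambda^{-2}\qquad\text{for all }x .
\end{equation}

Let $d$ and $m_d$ be given by Lemma \ref{edge}, and let $r_*=\min(d_J,r_0/\Lambda)$. On $U$ define three scales:
\[
L=\min\Big(r_*,\frac{s^2}{100\rho}\Big),\qquad \ell=\min\Big(r_*,\frac{s^3}{100\rho^2}\Big),
\]
\[
\delta(x)=\sup\Big\{R\le\ell(x):\ R\int_{B_R(x)}H^4\le\ep^4\Big\}.
\]
Then $\delta\le\ell\le L$. The functions $L$ and $\ell$ are $\frac3{100}$-Lipschitz, and $\delta$ is $1$-Lipschitz. The correcting potential is
\[
\chi(x)=\Lambda\int\log\big(r(x,y)+\delta(y)\big)\,dm(y)+\Lambda^{-2}\int\log\big(r(x,y)+d\big)\,dm_d(y).
\]

We also need a cutoff near $Z$. With $u=\log(\rho/r_1)$ and $b_0=6/c_0^2$, set
\[
\psi_0=\frac u3-\frac{b_0}u\qquad\text{on }U\cap\{\rho\le r_0\}.
\]
Extend $\psi_0$ as a function of $\rho$ which is constant for $\rho\ge2r_0$ and satisfies $|\na^j\psi_0|\le Cr_0^{-j}$, $j=1,2$, for $\rho\ge r_0$. If $Z$ is empty, take $\psi_0=0$. Finally put
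\[
\psi=\psi_0+\chi,\qquad\Phi=e^{3\psi},\qquad\varphi^2=\Phi H^3 ,
\]
with $\Phi=0$ outside $U$. For each fixed filling, $\psi$ is locally $C^{1,1}$ in $U$, and $\Phi$ vanishes exponentially at $\pl U$ while all other quantities grow at most like a power of $1/s$. So \eqref{jac} applies to $\psi$.

\begin{lem}\label{weight}
{\rm(a)} If $|x-y|\le10L(y)$, then $\Phi(x)\le C\Phi(y)\big(1+|x-y|/\delta(y)\big)$.

{\rm(b)} If $\delta(y)<\ell(y)/2$, then $\displaystyle\int_{B_{3\delta(y)}(y)}\Phi H^4\ge c\,\ep^4\,\frac{\Phi(y)}{\delta(y)}$.
\end{lem}

\begin{proof}
The gradients of $\psi_0$ and of the second term of $\chi$ are at most $C/L$. Since $r(y,z)+\delta(z)\ge\delta(y)$, \eqref{small} shows that the first term of $\chi$ increases from $y$ to $x$ by at most
\[
\frac2\Lambda\log\Big(1+\frac{|x-y|}{\delta(y)}\Big)+\frac{C\Lambda|x-y|}{r_0}.
\]
This gives (a) for $\Lambda\ge6$.

For (b), start at $y$. As long as the ball of radius $\delta$ about the current point contains a point where $\delta$ is less than half as large, move to that point. The process stops at some $y'$ with $|y'-y|\le2\delta(y)$, $\delta(y')\le\delta(y)$, and $\delta\ge\delta(y')/2$ on $B'=B_{\delta(y')}(y')$. Since $\delta(y')<\ell(y')$, we have $\int_{B'}H^4=\ep^4/\delta(y')$. By (a), $\Phi\ge c\,\Phi(y)\delta(y')/\delta(y)$ on $B'$.
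\end{proof}

\subsection{The weighted estimate}

\begin{prop}\label{main}
The parameters $\ep,\Lambda,r_0,J$ can be chosen so that, for every $r_1$ and all large $i$,
\begin{equation}\label{mainest}
\int\Phi\Big(|\na E|^2+\frac{H^4}{s^2}\Big)\le C'\int\Phi\,\ell^{-3}\,dm .
\end{equation}
\end{prop}

\begin{proof}
Write $N(x)=\int n_{\delta(y)}(r(x,y))\,dm(y)$ and
\begin{gather*}
\mathcal G=\int\big(|\na\varphi|_P^2+\Phi|\na E|^2\big),\qquad\mathcal N=\int\Phi H^4N,\\
\mathcal I=\int\Phi\,\delta^{-3}dm,\qquad\mathcal R=\int\Phi\,\ell^{-3}dm .
\end{gather*}

\emph{Step 1: the Weyl tensor.} Exchanging the order of integration in $\mathcal N$ and applying Lemma \ref{weight}(b) at the points where $\delta<\ell/2$ gives
\begin{equation}\label{IN}
\mathcal I\le C\ep^{-4}\mathcal N+C\mathcal R .
\end{equation}
Lemma \ref{local} applies with $R=\delta=\delta(x)$. We use it together with H\"older's inequality to estimate $H^2|W|^2$. For $|E|^2$ we interpolate between $\|\na E\|_{L^2}$ and \eqref{EL1}. The result is
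\[
\int_{B_{\theta\delta}(x)}\Big(H^2|W|^2+\frac{|E|^2}{\delta^2}\Big)\le C\ep^2\int_{B_{\delta/2}(x)}|\na E|^2+C_\ep\delta^{-3}m(B_{\delta/2}(x)).
\]
Both $\Phi$ and $\delta$ vary by a bounded factor on $B_{\delta/2}(x)$. Multiply by $\Phi(x)\delta(x)^{-3}$ and integrate in $x$. Using also \eqref{Ha} and $dm\ge c\,dv_\gamma$ on $U$, we obtain
\begin{equation}\label{step1}
\int\Phi\Big(H^2|W|^2+H^4a^2+\frac{H^2a^2}{\delta^2}\Big)\le C\ep^2\mathcal G+C_\ep\mathcal I+C\int\Phi H^2 .
\end{equation}

\emph{Step 2: the Hessian of the weight.} Let
\[
X(x)=\Lambda\int_{r(x,y)\le L(x)}\frac{dm(y)}{(r(x,y)+\delta(y))^2}.
\]
By \eqref{small}, the same expression over $r(x,y)>L(x)$ is at most $CL^{-2}$. Also $d\ge L$. So \eqref{logker} gives
\[
P\cdot\na^2\chi\ge\tfrac23H\big(\Lambda N+\Lambda^{-2}N_d\big)-Ca\big(X+L^{-2}\big)-C_0H .
\]
On $\{\rho\le r_0\}$ put
\[
b=\rho\,\pl_\rho\psi_0=\frac13+\frac{b_0}{u^2},\qquad\beta=\frac16+\frac2{c_0u},\qquad P_{\rho\rho}=P(\na\rho,\na\rho).
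\]
Then $\beta\le b$ by the choice of $b_0$. Moreover $b/\rho^2$ is comparable to $s^{-2}$, and $\beta/\rho\le C/s$. Expanding $|\na\psi-\beta\rho^{-1}\na\rho|_P^2\ge0$ gives
\[
|\na\psi|_P^2\ge\frac{\beta b}{\rho^2}P_{\rho\rho}-\frac{CH|\na\chi|}s .
\]
A direct computation gives
\[
\rho^2P\cdot\na^2\psi_0=-\frac{2b_0}{u^3}P_{\rho\rho}+2b\,(H-P_{\rho\rho})+O(b\rho^2H).
\]
Now $c_0\beta b\ge c_0b/6+2b_0u^{-3}$ and $H-P_{\rho\rho}\ge-a$. For small $r_0$ we conclude that on $\{\rho\le r_0\}$
\[
P\cdot\na^2\psi_0+c_0|\na\psi|_P^2\ge\frac{cH-Ca}{s^2}-\frac{CH|\na\chi|}s .
\]
Altogether, on all of $U$,
\begin{equation}\label{step2}
\begin{split}
P\cdot\na^2\psi+c_0|\na\psi|_P^2\ge{}&\tfrac23H\big(\Lambda N+\Lambda^{-2}N_d\big)+\frac{cH}{s^2}-C_0H\\
&-Ca\big(X+L^{-2}\big)-\frac{CH|\na\chi|}s\,1_{\{\rho\le r_0\}} .
\end{split}
\end{equation}
We must estimate the terms in the second line after multiplication by $\Phi H^3$.

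\emph{Step 3: the terms containing $a$.} We have $H^3aX\le H^4a^2+H^2X^2$. By Cauchy--Schwarz and \eqref{small},
\[
X(x)^2\le2\int_{r(x,y)\le L(x)}\frac{dm(y)}{(r(x,y)+\delta(y))^4}.
\]
Write $\sigma=\delta(y)$. According as $H\ge1/\sigma$ or not, one of the two terms on the right bounds the left side of
\[
\frac{H^2}{(r+\sigma)^4}\le H^4n_\sigma(r)+\frac H{\sigma(r+\sigma)^4}.
\]
By Lemma \ref{weight}(a) and \eqref{morrey},
\[
\int_{r(x,y)\le L(x)}\frac{\Phi H}{\sigma(r+\sigma)^4}\,dx\le\frac{C\Phi(y)}{\sigma^2}\int\frac H{(r+\sigma)^3}\,dx\le\frac{C\Phi(y)}{\sigma^3}.
\]
Hence $\int\Phi H^2X^2\le C(\mathcal N+\mathcal I)$.

The definitions of $L$ and $\ell$ give $L^{-2}\le C(\ell s)^{-1}+r_*^{-2}$. With $c$ as in \eqref{step2}, it follows that
\[
CH^3aL^{-2}\le\frac c2\,\frac{H^4}{s^2}+C\frac{H^2a^2}{\delta^2}+H^4a^2+C'H^2 .
\]
The remaining terms containing $a$ are covered by \eqref{step1}.

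\emph{Step 4: the gradient of $\chi$.} The measure $\bar m=\Lambda m+\Lambda^{-2}m_d$ has total mass at most $C\Lambda$, and mass at most $C/\Lambda$ on each ball of radius $r_0$. We have $|\na\chi|\le\int r^{-1}d\bar m$. The part of this integral with $r(x,y)\ge s(x)/10$ is at most $C/(\Lambda s)+C_0$. For the other part we exchange the order of integration and apply \eqref{hardy} with $R=s(y)/5$. This gives
\[
\int_{\{\rho\le r_0\}}\frac{\varphi^2H|\na\chi|}s\le\frac C\Lambda\Big(\mathcal G+\int\frac{\Phi H^4}{s^2}\Big)+C_0\int\Phi H^4 .
\]

\emph{Step 5: conclusion.} Insert \eqref{step2} into \eqref{jac} with $p=3$. By \eqref{IN}, \eqref{step1} and Steps 3 and 4,
\begin{align*}
&c\,\mathcal G+\tfrac23\Lambda\mathcal N+\int\Phi H^4\Big(\frac c{s^2}+\frac{2N_d}{3\Lambda^2}\Big)\\
&\quad\le C\Big(\ep^2+\frac1\Lambda\Big)\mathcal G+C_\ep(\mathcal N+\mathcal R)+\frac C\Lambda\int\frac{\Phi H^4}{s^2}+C_0\int\Phi H^4+C'\int\Phi H^2 .
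\end{align*}
Fix $\ep$ small and then $\Lambda$ large, so that the terms $\mathcal G$, $\mathcal N$ and $\int\Phi H^4s^{-2}$ on the right are absorbed. Then fix $r_0$. We have $C'H^2\le H^4+C'$ after enlarging $C'$, and $\int\Phi\le C\mathcal R$. Using \eqref{IN} and \eqref{step1} once more, we arrive at
\begin{equation}\label{step5}
\mathcal G+\int\Phi\Big(\frac{H^4}{s^2}+H^4N_d+H^2|W|^2\Big)\le C_0\int\Phi H^4+C'\mathcal R .
\end{equation}
Lemma \ref{edge} now gives
\[
J\int\Phi H^4\le C_0\int\Phi H^4+C'\mathcal R+C_J\int\Phi H^3 .
\]
Since $C_0$ does not depend on $J$, we may fix $J$ so large that this implies $\int\Phi H^4\le C'\mathcal R$. Then \eqref{step5} proves \eqref{mainest}.
\end{proof}

\subsection{The energy does not concentrate}

\begin{prop}\label{noatom}
The set $Z$ is empty.
\end{prop}

\begin{proof}
Suppose not. We find a nearly flat neck around a point of $Z$, and apply the Gauss--Bonnet formula to the region which it cuts off.

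\emph{Step 1: the mean curvature is small on a neck.} Let $z\in Z$ maximize
\[
\Phi_*=\exp\Big(3\Lambda\int\log(r(z,y)+r_1)\,dm(y)\Big),
\]
and let $\Phi_*$ denote the maximum. The second term of $\chi$ is bounded by $C'$. If $z'\in Z$ is nearest to $x$, then $r(x,y)+\delta(y)\le C(r(z',y)+\rho(x))$ for $y\in U$. So \eqref{small} gives
\[
\Phi\le C'\Phi_*(\rho/r_1)^2e^{-3b_0/u}\qquad\text{on }U .
\]
Since $\ell^{-3}\le C'\rho^6s^{-9}$, Proposition \ref{main} yields
\begin{equation}\label{omega}
\int\frac{\Phi H^4}{s^2}\le C'\Phi_*r_1^{-3}\omega,\qquad\omega=\int\frac{r_1}\rho\,dm .
\end{equation}
By dominated convergence, $\limsup_i\omega\to0$ as $r_1\to0$.

Fix a large number $n$ and consider the annulus $\Omega=\{2r_1\le|x-z|\le nr_1\}$. By \eqref{small} again, $\Phi\ge c'_n\Phi_*\delta/r_1$ on $\Omega$. If $\delta<\ell/2$ at a point of $\Omega$, then Lemma \ref{weight}(b) makes the left side of \eqref{omega} at least $c_n'\Phi_*r_1^{-3}$. This is impossible when $\omega$ is small. Thus $\delta\ge c_n'r_1$ on $\Omega$, and \eqref{omega} gives
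\[
r_1\int_\Omega H^4\le C_n'\omega .
\]

By a diagonal argument we obtain a point $z\in Z$, a subsequence, and radii $\rho_i\to0$ such that for every fixed $n$
\begin{equation}\label{neck}
\rho_i\int_{B_{n\rho_i}\setminus B_{\rho_i/n}}H^4\to0,\qquad\mu_i(Q_{n\rho_i}\setminus Q_{\rho_i/n})\to0,\qquad\liminf\mu_i(Q_{\rho_i/n})>0 .
\end{equation}
The balls and boxes here are centered at $z$.

\emph{Step 2: the neck is Euclidean.} Rescale so that $\rho_i=1$. Then $\Sigma$ converges to $\R^3$. By Lemmas \ref{local} and \ref{conv}, a neighborhood of $\R^3\setminus\{0\}$ converges in $W^{1,5}_{\rm loc}$ to the flat collar $\{0\le y^0<c|y'|\}\subset\R\times\R^3$, on which $t=y^0$.

Along paths that stay away from $\Sigma$, the Bishop--Gromov inequality propagates the volume lower bound of the collar. By \eqref{neck} and $\ep$-regularity \cite{An89,BKN}, the interiors converge smoothly to a connected flat manifold $M_\infty$ containing the open collar. The functions $t$ converge to a locally semiconcave function $t$ on $M_\infty$, whose sets $\{t\ge t_0\}$, $t_0>0$, are complete.

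The points with $t\le t_1$ whose nearest boundary point lies in $B_R(z)$ have volume at most $Ct_1R^3$. So almost every point of $M_\infty$ is joined to $\R^3\setminus\{0\}$ by a normal segment of length $t$. The neighboring parallel segments provide an affine function which touches $t$ from above at that point. Being semiconcave, $t$ is therefore locally concave.

The component of $\{t\ge t_0\}$ which meets the collar is thus a complete flat manifold with locally convex boundary. Its universal cover is isometric to a convex subset of $\R^4$. This subset contains a lift of the simply connected region $\{t_0\le y^0<c|y'|\}$, whose bottom consists of boundary points. Hence it is the half-space $\{y^0\ge t_0\}$. That region has Euclidean volume growth and projects injectively, so the deck group is finite. As it acts freely, it is trivial.

Letting $t_0\to0$, we obtain embeddings into $M$ of the half-annulus $\{1\le|y|\le2,\ y^0\ge0\}$ under which $g_i$ converges in $W^{1,5}$ to the Euclidean metric. Their flat faces go to $\Sigma$ by normal coordinates at $z$. By Lemma \ref{harm}(b), their images stay a definite distance away from $z$.

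\emph{Step 3: Gauss--Bonnet.} The outer hemisphere cuts from $M$ a region $V$ containing $z$. Its boundary is a three-sphere, so $V$ is acyclic by Alexander duality.

Choose a vector field $Y$ on $V$ with isolated zeros which equals $\nu$ on $V\cap\Sigma$ and equals $-Dy^0/|Dy^0|$ on the half-annulus. By the Poincar\'e--Hopf theorem, the total index of $Y$ minus the Euler characteristic of $V$ depends only on the homotopy class of $Y$ on the half-annulus, among nowhere vanishing fields pointing outward along $\Sigma$. Comparison with a constant field on the Euclidean half-ball shows that the total index is zero.

Let $\zeta$ be a cutoff function which equals one inside the half-annulus and zero outside it. Let $\Pi$ be Chern's transgression form \cite{Ch} on the unit tangent bundle. Stokes' theorem gives the local version of \eqref{GB}:
\[
\int_V\zeta\Big(\frac18|W|^2+3\kappa^2\Big)-\int_{V\cap\Sigma}\zeta\,(G\cdot A+\det A)=\pm4\pi^2\int_Vd\zeta\wedge Y^*\Pi .
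\]
On the half-annulus $|Y^*\Pi|\le C(|DY|^3+|\mathrm{Rm}||DY|)$, and this tends to zero in $L^1$.

The identity is scale invariant. In the original scale, \eqref{det} and \eqref{morrey} now give $\mu_i(Q_{\rho_i/n}(z))\to0$ for some fixed $n$. This contradicts \eqref{neck}.
\end{proof}

\subsection{Proof of Theorem B}

Since $Z$ is empty, $U=\Sigma$ and $\ell=r_*$. By \eqref{small}, $c'\delta^{1/2}\le\Phi\le C'$ when $\Lambda\ge12$. The right side of \eqref{mainest} is bounded, so Lemma \ref{weight}(b) gives $\delta\ge c'$. Hence $\Phi\ge c'$, and \eqref{mainest} and Lemma \ref{local} yield
\begin{equation}\label{L4}
\int\big(H^4+|W|^4\big)\le C'.
\end{equation}
Lemma \ref{local} also provides harmonic charts of a fixed size at all points of $\Sigma$.

Take $\psi=0$ in \eqref{jac} and use $P\ge c\gamma/H$. For $f=H^{(p-1)/2}$ we get
\[
\int|\na f|^2\le Cp^2\int\big(H^2+|W|^2\big)f^2 .
\]
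By \eqref{L4} the potential $H^2+|W|^2$ is bounded in $L^2(\Sigma)$, and $2>\frac32$. Moser's iteration on $(\Sigma,\gamma)$ gives $H\le C'$. \qed

\section{Existence of Einstein fillings}

\subsection{Connectedness}

Marques \cite{Ma} proved, using Ricci flow with surgery, that the space of metrics of positive scalar curvature on $S^3$ is path connected. We can therefore join any such metric by a smooth path $\gamma_\tau$, $\tau\in[0,1]$, to a round metric $\gamma_0$ of any radius.

\subsection{The Fredholm property}

Fix $\kappa$, $k\ge5$ and $\alpha\in(0,1)$. Let $\mathcal E$ be the space of $C^{k,\alpha}$ solutions of $\Ric_g=-3\kappa g$ on $M$, modulo $C^{k+1,\alpha}$ diffeomorphisms equal to the identity on $\Sigma$. We use the following results of Anderson \cite[Theorems 1.1 and 1.2, Proposition 2.5]{An08}, which apply because $\pi_1(M,\Sigma)=0$.

\begin{itemize}
\item $\mathcal E$ is a smooth Banach manifold, with local slices given by the Bianchi gauge.
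\item The tangent space of $\mathcal E$ is the kernel of the surjective operator $D^*D-2\mathring R$ on symmetric tensors $h$ with $\dv h=\frac12d\operatorname{tr}h$ on $\Sigma$.
\item Adding the conformal class of $g|_{T\Sigma}$ and the mean curvature as boundary data gives an elliptic problem of index zero.
\end{itemize}

The boundary metric itself is not an elliptic datum, so we prescribe it indirectly. Let $\mathcal O\subset\mathcal E$ be the open set where $H>|A|$. Given $\gamma$ with $R_\gamma>0$, define $v>0$ by $dv_{g|T\Sigma}=v^6dv_\gamma$, and put
\[
\Psi_\gamma(g)=\Big([g|_{T\Sigma}]-[\gamma],\ \ v^5\big(H^2-|A|^2-6\kappa\big)-R_\gamma\Big).
\]
Here $C^{k,\alpha}$ conformal classes are identified with trace-free tensors by the exponential map at a fixed metric. The second component lies in $C^{k-1,\alpha}(\Sigma)$.

\begin{lem}\label{fredholm}
The map $\Psi_\gamma$ is smooth and Fredholm of index zero on $\mathcal O$. It vanishes exactly when $g|_{T\Sigma}=\gamma$. At a zero, the kernel of its differential consists of the infinitesimal Einstein deformations with $h|_{T\Sigma}=0$.
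\end{lem}

\begin{proof}
At a zero, $g|_{T\Sigma}=v^4\gamma$. The Gauss equation becomes $-8\Delta_\gamma v+R_\gamma v=R_\gamma$, so $v=1$. The converse is clear, and the linearization of this argument identifies the kernel.

The principal part of the differential of the second component is $2v^5P\cdot A'(h)$, with $P>0$. We check the complementing condition. Let $h$ be a constant tensor times $e^{i\xi\cdot y'-|\xi|y^0}$ on a half-space, satisfying the gauge condition, with tangential part $f$ times the identity. Then $h$ solves the linearized Ricci-flat equation, and the linearized Gauss equation gives $|\xi|^2f=0$. The tangential part of the gauge condition gives $h_{0j}=-i\xi_jh_{00}/(2|\xi|)$. Consequently
\[
A'(h)=\pm\frac{\xi\otimes\xi}{2|\xi|}\,h_{00},
\]
and $P\cdot A'(h)=0$ forces $h=0$.

The same calculation applies to every positive definite tensor in place of $P$. Deforming $P$ linearly to the boundary metric leads to Anderson's boundary conditions, so the index is zero.
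\end{proof}

\subsection{Closedness}

\begin{proof}[Proof of Theorem C]
Along a subsequence we have $|A|\le C$, the bound \eqref{L4}, and boundary charts of a fixed size. In coordinates on $\Sigma$ the rows of $A$ have curl bounded in $L^4$, by \eqref{GC}. Since $A$ is symmetric, two applications of the Poincar\'e lemma give locally $A=\pl^2f+Y$, with $Y$ symmetric and bounded in $W^{1,4}\subset C^{1/4}$.

The equation $H^2-|A|^2=S$ is now a uniformly elliptic concave equation for $f$, after taking the square root, and it has H\"older coefficients. The Evans--Krylov--Caffarelli estimate \cite{CC} bounds $A$ in some $C^\alpha$. Differentiating the equation and using the $L^4$ theory then bounds $A$, and hence $E$, in $W^{1,4}(\Sigma)$.

The system \eqref{metricsys} of the appendix now bounds $g$ in $C^{1,\alpha}$ near $\Sigma$. The estimate \eqref{weylest} with $q=5$ bounds $W$ in $C^{1/5}$. Therefore $Y$ and $A$ are bounded in $C^{1,\alpha}$, for a possibly smaller $\alpha$. Repeating the cycle with Schauder estimates bounds all derivatives of $g$ on a collar of fixed width. This argument also shows that the zeros of $\Psi_\gamma$ have smooth representatives.

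Since $t\le C$, the volume is bounded, and the Bishop--Gromov inequality gives uniform noncollapsing off the collar. Suppose that the curvature is unbounded. Rescaling at its maximum and using Lemma \ref{energy} produces a nonflat Ricci-flat ALE manifold with some group $\Gamma$ \cite{An89,BKN}, whose compact core embeds in $S^4$.

Such a manifold does not exist \cite{CG}; we recall why. By the Mayer--Vietoris sequence the core is a rational homology ball. By Crisp--Hillman \cite{CH}, $\Gamma$ is trivial, the quaternion group, or the binary icosahedral group. In the first case the manifold is flat by volume comparison. In the other two, the eta invariant of $S^3/\Gamma$ has $|\eta|=\frac34$ or $\frac{361}{180}$. Both values violate Nakajima's inequality \cite{Na}, which for a rational homology ball reads $2(1-1/|\Gamma|)\ge3|\eta|$.

So the curvature is bounded, and the Cheeger--Gromov theorem gives smooth convergence. The limit has $H\ge c$.
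\end{proof}

\begin{proof}[Proof of Theorem A]
For the unit round metric and $\kappa=0$, Proposition \ref{round} and Lemma \ref{fredholm} show that $\Psi_\gamma$ has exactly one zero, and that its differential there is invertible. By Theorem C, all fillings of the unit round metric converge to this zero as $\kappa\to0$. The implicit function theorem, applied in the Bianchi gauge with $\kappa$ as a parameter, gives the same conclusion for small $\kappa$. After rescaling, for each $\kappa\ge0$ there is a round metric $\gamma_0$ such that $\Psi_{\gamma_0}$ has exactly one zero, and this zero is regular.

Join $\gamma_0$ to $\gamma_1=\gamma$ by a path of positive scalar curvature. The map $(g,\tau)\mapsto\Psi_{\gamma_\tau}(g)$ is Fredholm of index one on $\mathcal O\times[0,1]$, and its zero set is compact by Theorem C. Fredholm maps are locally proper, so it is proper on a closed neighborhood of that set.

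Suppose that $\Psi_{\gamma_1}$ has no zero. By the Sard--Smale theorem \cite{Sm}, the preimage in this neighborhood of a small regular value is a compact one-manifold. It has exactly one boundary point at $\tau=0$ and none at $\tau=1$, which is impossible. Hence $(\gamma,\kappa)$ has a filling.
\end{proof}

\appendix
\section{Harmonic coordinates at the boundary}

We prove Lemma \ref{local} by the method of \cite{AKKLT}, with the mean curvature controlled only in $L^4$.

A \emph{harmonic chart of size $R$} at $x\in\Sigma$ is a system of harmonic functions $y^0,\dots,y^3$ mapping a neighborhood of $x$ diffeomorphically onto $\{|y|<R,\ y^0\ge0\}$. We require that on $\Sigma$ we have $y^0=0$ and $y^1,y^2,y^3$ are normal coordinates of $\gamma$ centered at $x$, and that
\[
\sup|g_{\alpha\beta}-\delta_{\alpha\beta}|+R^{1/5}\|\pl g\|_{L^5}\le\tau_0 .
\]
Here $\tau_0$ is a small absolute constant. Each smooth metric has charts of some uniform positive size.

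In such a chart, Bochner's formula and the polarization of \eqref{reilly} give
\begin{equation}\label{metricsys}
\begin{aligned}
\Delta_gg^{\alpha\beta}&=2\langle D^2y^\alpha,D^2y^\beta\rangle-6\kappa g^{\alpha\beta}&&\text{in }M,\\
\pl_\nu g^{00}&=-2Hg^{00}&&\text{on }\Sigma,\\
\pl_\nu g^{0j}&=-2Hg^{0j}-\gamma^{jk}\pl_k\sqrt{g^{00}}+\sqrt{g^{00}}\,\Delta_\gamma y^j&&\text{on }\Sigma,\\
g^{jk}&=\gamma^{jk}+g^{0j}g^{0k}/g^{00}&&\text{on }\Sigma .
\end{aligned}
\end{equation}

\begin{lem}\label{conv}
Consider rescaled fillings with harmonic charts of size one. Suppose that the boundary metrics converge smoothly to the flat metric, that $\kappa\to0$, and that $\|H\|_{L^4}+\|W\|_{L^2}\to0$ in the charts. Then a subsequence of the metrics converges strongly in $W^{1,5}$, on smaller half-balls, to a smooth flat metric with totally geodesic boundary.
\end{lem}

\begin{proof}
Let $p=16/3$. The coefficients of $\Delta_g$ are uniformly H\"older continuous. The interior right side of \eqref{metricsys} is bounded in $L^{5/2}\subset W^{-1,p}$, and $L^4(\Sigma)\subset W^{-1/p,p}(\Sigma)$. The Neumann estimates bound first $g^{00}$ and then $g^{0j}$ in $W^{1,p}_{\rm loc}$. The Dirichlet estimate then bounds $g^{jk}$.

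In the interior a subsequence converges smoothly, so the convergence is strong in $W^{1,5}_{\rm loc}$. The limit is flat and solves \eqref{metricsys} with $H=0$. It is therefore smooth up to the boundary, and the Gauss equation gives $A=0$.
\end{proof}

Transition maps between such charts converge in $W^{2,5}$, since their second derivatives are expressed by Christoffel symbols. The charts can therefore be patched in the usual way.

\begin{proof}[Proof of Lemma \ref{local}]
\emph{Existence of the chart.} Suppose that it fails along a sequence with $\ep_0,\theta\to0$. Choose a point of $B_R(x)$ which nearly minimizes the ratio of the largest chart size to the distance from $\pl B_R(x)$, and rescale so that this chart size is one. Then there are charts of size $\frac14$ at all points of arbitrarily large boundary balls about that point. By Lemma \ref{harm}(b), these balls include all boundary points within any fixed $g$-distance.

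Lemma \ref{conv} applies in these charts. Volume comparison and $\ep$-regularity apply in the interior. The limit is a complete flat manifold whose boundary is a single totally geodesic $\R^3$. Its universal cover is a half-space or a slab, and the deck group has order at most two, hence is trivial. As the boundary is connected, the limit is a half-space.

Thus $g$ converges to the Euclidean metric in $W^{1,5}$ on large half-balls. Solve the Dirichlet problem for $\Delta_g$ on a large smooth subdomain, with the Euclidean coordinates as boundary values. The solutions converge to these coordinates in $W^{2,5}$, so they form harmonic charts of size two. This is a contradiction.

\emph{The estimate.} Rescale the chart to size one, and apply the Gram--Schmidt process to $\pl_1,\pl_2,\pl_3,\pl_0$. In the resulting frame $W$ is determined by the two matrices $E=W(\cdot,e_0,\cdot,e_0)$ and $E^*=(*W)(\cdot,e_0,\cdot,e_0)$. On $\Sigma$ the first is our tensor $E$, written in a frame that depends only on $\gamma$. With a suitable orientation, the Bianchi identity reads
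\[
\pl_0E=\operatorname{curl}E^*,\qquad\pl_0E^*=\operatorname{curl}E,\qquad\dv E=\dv E^*=0,
\]
up to errors $O(\tau_0|\pl W|+|\pl g||W|)$.

For the constant coefficient system, $\Delta E$ is a divergence of the errors. So the Dirichlet estimate bounds $\pl E$ in $L^q$. The equations and the div--curl estimate on the slices $\{y^0=\text{const}\}$ then bound $\pl E^*$. After a cutoff, the errors are absorbed by the Sobolev inequality and the smallness of $\tau_0$. Starting from $q=2$ and iterating, we obtain for each fixed $2\le q\le5$
\begin{equation}\label{weylest}
\|W\|_{W^{1,q}(\{|y|<1/2\})}\le C\Big(\|E\|_{W^{1-1/q,q}(\{|y|<1\}\cap\Sigma)}+\|W\|_{L^2(\{|y|<1\})}\Big).
\end{equation}

Take $q=16/7$. Then $W^{1,q}$ has trace in $L^4$, and $W^{1,2}(\Sigma)\subset W^{1-1/q,q}(\Sigma)$ locally. Also $\|E\|_{W^{1,2}}\le C(\|\na E\|_{L^2}+\|E\|_{L^1})$, and the last term is bounded by \eqref{EL1}. Decrease $\theta$ so that the chart lies in $Q_{R/2}(x)$, and scale back.
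\end{proof}

\begin{thebibliography}{99}
\bibitem{AA} Z. An and M. Anderson, \emph{Well-posed geometric boundary data in General Relativity, I: Dirichlet boundary data}, arXiv:2505.07128.
\bibitem{AH} Z. An and L.-H. Huang, \emph{Local structure theory of Einstein manifolds with boundary}, arXiv:2405.17577.
\bibitem{An89} M. Anderson, \emph{Ricci curvature bounds and Einstein metrics on compact manifolds}, J. Amer. Math. Soc. 2 (1989).
\bibitem{An08} M. Anderson, \emph{On boundary value problems for Einstein metrics}, Geom. Topol. 12 (2008); arXiv:math/0612647.
\bibitem{AKKLT} M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas and M. Taylor, \emph{Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem}, Invent. Math. 158 (2004).
\bibitem{BKN} S. Bando, A. Kasue and H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. 97 (1989).
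\bibitem{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991).
\bibitem{BY} J. D. Brown and J. W. York, \emph{Quasilocal energy and conserved charges derived from the gravitational action}, Phys. Rev. D 47 (1993).
\bibitem{CC} L. Caffarelli and X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc., 1995.
\bibitem{CG} S.-Y. A. Chang and Y. Ge, \emph{Compactness of conformally compact Einstein manifolds in dimension 4}, Adv. Math. 340 (2018).
\bibitem{Ch} S.-S. Chern, \emph{On the curvatura integra in a Riemannian manifold}, Ann. of Math. 46 (1945).
\bibitem{CH} J. Crisp and J. Hillman, \emph{Embedding Seifert fibred 3-manifolds and $\mathrm{Sol}^3$-manifolds in 4-space}, Proc. London Math. Soc. 76 (1998).
\bibitem{GL} P. Guan and S. Lu, \emph{Curvature estimates for immersed hypersurfaces in Riemannian manifolds}, Invent. Math. 208 (2017).
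\bibitem{He} E. Heinz, \emph{On Weyl's embedding problem}, J. Math. Mech. 11 (1962).
\bibitem{LW} C.-Y. Lin and Y.-K. Wang, \emph{On isometric embeddings into anti-de Sitter spacetimes}, Int. Math. Res. Not. (2015).
\bibitem{Liu} H. Liu, \emph{A compactness theorem for hyperk\"ahler 4-manifolds with boundary}, arXiv:2202.07151.
\bibitem{Lo} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness}, arXiv:2610.18793.
\bibitem{Ma} F. C. Marques, \emph{Deforming three-manifolds with positive scalar curvature}, Ann. of Math. 176 (2012).
\bibitem{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e--Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.
\bibitem{MW} P. Miao and X. Wang, \emph{Boundary effect of Ricci curvature}, J. Differential Geom. 103 (2016).
\bibitem{Na} H. Nakajima, \emph{Self-duality of ALE Ricci-flat 4-manifolds and positive mass theorem}, Adv. Stud. Pure Math. 18-I (1990).
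\bibitem{Ni} L. Nirenberg, \emph{The Weyl and Minkowski problems in differential geometry in the large}, Comm. Pure Appl. Math. 6 (1953).
\bibitem{Po} A. V. Pogorelov, \emph{Extrinsic Geometry of Convex Surfaces}, Amer. Math. Soc., 1973.
\bibitem{Qi} G. Qiu, \emph{Interior Hessian estimates for $\sigma_2$ equations in dimension three}, Front. Math. 19 (2024).
\bibitem{Sc} J.-M. Schlenker, \emph{Einstein manifolds with convex boundaries}, Comment. Math. Helv. 76 (2001).
\bibitem{SY} R. Shankar and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. 201 (2025).
\bibitem{Sm} S. Smale, \emph{An infinite dimensional version of Sard's theorem}, Amer. J. Math. 87 (1965).
\bibitem{WY} M. Warren and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. 62 (2009).
\bibitem{Wi} E. Witten, \emph{A note on boundary conditions in Euclidean gravity}, Rev. Math. Phys. 33 (2021).
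\end{thebibliography}
\end{document}
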